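# Lubin's conjecture on commuting $p$-adic power series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ and $u$ be commuting power series over the integers $\mathcal O$ of a finite extension of $\mathbf Q_p$, with $f$ noninvertible of finite Weierstrass degree and $u$ invertible of infinite order. We prove that, over an unramified extension, $f$ and $u$ are induced by endomorphisms of a formal group on its quotient by a finite cyclic group of automorphisms. If the iterates of $f$ have simple roots, then $f$ and $u$ are themselves endomorphisms of a formal group over $\mathcal O$. This proves both standard forms of Lubin's conjecture, in every height and over every such base.

## 1. Introduction

Let $K/\mathbf Q_p$ be a finite extension, with ring of integers $\mathcal O$, uniformizer $\pi$ and residue field $k$. Roots are taken in the open unit disc $D\subset\mathbf C_p$, and "formal group" means one-dimensional commutative formal group law. Our standing hypothesis is:

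> **(H)** $f,u\in X\mathcal O[[X]]$ commute under composition, $f$ is noninvertible and nonzero modulo $\pi$, and $u$ is invertible of infinite order.

Lubin [Lu94, p. 341] suggested that there must then be "a formal group somehow in the background". The series need not be endomorphisms of an integral formal group ([Lu94, p. 344]; see also [Li02]). For example, $4X+X^2$ and $9X+6X^2+X^3$ over $\mathbf Z_2$ come from the quotient of $\widehat{\mathbf G}_m$ by inversion. Two precise conjectures have been formulated.

**Conjecture I** ([Sa05, p. 131]). *If $f'(0)$ is a uniformizer and all iterates of $f$ have simple roots, then $f$ and $u$ are endomorphisms of a formal group over $\mathcal O$.*

**Conjecture II** ([Be19], [Po24]). *Under (H) there are, over the integers of a finite extension of $K$, a formal group $S$, endomorphisms $f_S,u_S$ of $S$, and a nonzero series $h$ without constant term, such that $f\circ h=h\circ f_S$ and $u\circ h=h\circ u_S$.*

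### Previous results

* Specter [Sp18] proved Conjecture I for $K=\mathbf Q_p$ and $f$ of Weierstrass degree $p$.
* Berger [Be19] settled the simple-root case over $\mathbf Z_p$ in every finite height. In [Be17, Be19] he also treated larger fields under additional hypotheses, notably that many invertible series commute with $f$, and studied the case where all nonzero roots of the iterates have the same multiplicity.
* Debaisieux [De26] treated arbitrary $K$ when the Weierstrass degree is $p$, the roots are simple, $f'(0)$ is a uniformizer of $\mathbf Z_p$, and $u'(0)\in\mathbf Z_p^\times$. He records the remaining cases as open.
* Poyeton [Po24] gave a criterion for semiconjugacy to a Lubin–Tate group and proved Conjecture II when $f\equiv X^p \pmod\pi$. He also raised the question whether the extension of $K$ can always be taken unramified.

### New results

**Theorem A.** *Assume (H), and that all iterates of $f$ have simple roots. Then $f$ is an endomorphism of a unique formal group $F$ over $\mathcal O$. Every series in $X\mathcal O[[X]]$ that commutes with $f$ is an endomorphism of $F$.*

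**Theorem B.** *Assume (H). There are a finite unramified extension $K'/K$ with integers $\mathcal O'$, a formal group $S$ of finite height over $\mathcal O'$, an integer $d\ge1$, and a series $h\in T^d\,\mathcal O'[[T]]^\times$ with the following properties.*

1. *For every $g\in X\mathcal O[[X]]$ commuting with $f$ there is $g_S\in\operatorname{End}_{\mathcal O'}(S)$ with $g\circ h=h\circ g_S$.*
2. *$\operatorname{Aut}_{\mathcal O'}(S)$ contains the group $\mu_d$ of all $d$-th roots of unity, and $h$ is invariant under it.*
3. *All but finitely many roots of the iterates of $f$ have multiplicity $d$. The other multiplicities divide $d$.*

Thus Conjecture II holds, the extension can be taken unramified, and $h$ can be taken to be the quotient map $S\to S/\mu_d$.

**Corollary C.** *Conjecture I holds, even without the hypothesis on simple roots, and whether or not $f$ vanishes modulo $\pi$.*

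*Proof.* Let $\lambda=f'(0)$ be a uniformizer. If $f\not\equiv0\pmod \pi$, Theorem B gives $\lambda=f_S'(0)^d$ in an unramified extension. Hence $d=1$, and Theorem A applies. If $f\equiv0\pmod\pi$, the series $f^{\circ n}/\lambda^n$ are integral and converge to some $L\in X+X^2\mathcal O[[X]]$. This series linearizes $f$, hence also $u$, so we may take $F=L^{-1}(L(X)+L(Y))$. ∎

### Method

Section 3 gives a short independent proof of Theorem A. It adapts Berger's induction on coefficients [Be19]. The new ingredient is a parameter $c$, varying in a compact set, which allows us to use only iterates of $u$.

Theorem B is proved in four steps.

* Near the boundary of $D$, suitable iterates of $u$ act as translations. This produces a formal group over a ring of functions on the boundary (§4).
* Deformation theory shows that this group is a twist of a constant group $S$ (§5).
* Comparing two untilts of one field of characteristic $p$ shows that almost all roots have the same multiplicity $d$ (§6).
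* The translation action then extends over a cyclic cover of $D$ of degree $d$, which yields $h$ (§7).

The idea that automorphisms near the identity produce translations is inspired by Chai [Ch08]. The embedding into Witt vectors in §6 is of the kind used in [KR09], [Sp18] and [Po24].

## 2. Preliminaries

Assume (H) from now on. We write $f^n$ for the $n$-th iterate of $f$, and a bar for reduction modulo $\pi$. The Gauss norm of radius $r$ is $|\cdot|_r$, and $\|\cdot\|=|\cdot|_1$. Endomorphisms of formal groups in characteristic zero are identified with their linear coefficients. Let $\breve K$ be the completion of the maximal unramified extension $K^{\rm ur}$, with integers $\breve{\mathcal O}$ and residue field $\bar k$.

Put $\lambda=f'(0)$. Then $\lambda\ne0$. Otherwise $f$ would have order $m\geq2$ at $0$, and $u'(0)^{m-1}=1$. Some iterate of $u$ would then be $v=X+bX^j+\cdots$ with $b\neq0$ and $j\ge2$. But $f\circ v-f$ has order $m+j-1$, whereas $v\circ f-f$ has the larger order $mj$.

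We use two results of Lubin.

* **(L1)** [Lu94, Props. 1.2, 1.3, 2.2] There is a unique $L\in X+X^2K[[X]]$ with $L\circ f=\lambda L$. It converges on $D$, and $L\circ g=g'(0)L$ for every $g\in X\mathcal O[[X]]$ commuting with $f$.
* **(L2)** [Lu94, Thm. 6.3, Cor. 6.2.1] We have $\bar f(X)=f_0(X^q)$, where $q>1$ is a power of $p$ and $f_0\in Xk[[X]]$ is invertible.

By (L1), $u'(0)$ is not a root of unity. By (L2), $\kappa:=\|f'\|$ satisfies $0<\kappa<1$.

The iterates $f^n$ tend to $0$ uniformly on closed subdiscs, and $L=\lambda^{-n}L\circ f^n$. So the zero set $\Lambda$ of $L$ is the set of roots of the iterates of $f$. For $\alpha\in\Lambda$, the integer $m(\alpha)=\operatorname{ord}_\alpha L$ is the multiplicity of $\alpha$ in every iterate that vanishes at $\alpha$.

**Lemma 2.1.**

1. *$L$ is unbounded on $D$. If $g\in X\mathcal O[[X]]$ and $L\circ g=cL$ with $c\ne0$, then $\bar g\ne0$.*
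2. *All zeros of $L'$ and of $f'$ lie in $\Lambda$.*
3. *The function $A=L/L'$ is holomorphic on $D$. For $\alpha\in\Lambda$ we have $A(\alpha)=0$ and $A'(\alpha)=1/m(\alpha)$. For every nonzero $g$ commuting with $f$ we have $A\circ g=g'A$.*

*Proof.* Since $f(D)=D$, we have $\sup|L|=|\lambda|\sup|L|$, so $L$ is unbounded. If $\bar g=0$, then $L\circ g$ is bounded. This proves (1).

The identity $L'(u)u'=u'(0)L'$ shows that $u$ permutes the finitely many zeros of $L'$ of any given absolute value. Such a zero $\alpha$ is therefore fixed by some $u^j$. Then $L(\alpha)=u'(0)^jL(\alpha)$, so $L(\alpha)=0$. Zeros of $f'$ are zeros of $L'$, because $L'(f)f'=\lambda L'$. This proves (2), and (3) follows. ∎

Fix $\rho\in|\mathbf C_p^\times|$ with $\rho<1$, larger than the absolute values of all zeros of $f$ and $f'$. Put $\rho_n=\rho^{1/q^n}$, and let $s$ be the number of zeros of $f'$. For $\rho\le|x|<1$ we have $|f(x)|=|x|^q$ and $|f'(x)|=\kappa|x|^s$. Hence

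$$\rho^s\kappa^n\le|(f^n)'(x)|\le\kappa^n\qquad\text{whenever }|f^n(x)|\ge\rho. \tag{2.1}$$

The upper bound holds for all $|x|<1$.

## 3. Proof of Theorem A

Suppose that all $m(\alpha)$ equal $1$. Then $L'$ has no zeros by Lemma 2.1, so $L'\in1+X\mathcal O[[X]]$. The derivation $\partial_0=(1/L')\,d/dX$ therefore preserves $\mathcal O[[X]]$. For $c\in K$, Taylor's formula gives

$$F_c(X,Y):=L^{-1}\bigl(L(X)+cL(Y)\bigr)=\sum_{i\ge0}\partial_0^i(X)\frac{(cL(Y))^i}{i!}=\sum_{j\geq0}a_{c,j}(X)Y^j .$$

Each $a_{c,j}$ is a polynomial in $c$ with coefficients in $\mathcal O[[X]][1/\pi]$. Fix $\varepsilon>0$ with $\varepsilon|L|_\rho<|p|$. For $|c|\le\varepsilon$ the formula shows that $\|a_{c,j}\|\rho^j\to0$.

Since $u'(0)$ is not a root of unity, for every large $n$ some iterate $u_n$ of $u$ satisfies

$$u_n'(0)=1+c_n\lambda^n,\qquad |p|\varepsilon\le|c_n|\le\varepsilon .$$

Then $L\circ u_n=L+c_nL\circ f^n$, so $u_n=\sum_j a_{c_n,j}\cdot(f^n)^j$. This series converges on $|X|\le\rho_n$, a disc containing all roots of $f^n$. By Weierstrass division, for every $j$,

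$$u_n-\sum_{i\le j}a_{c_n,i}\cdot(f^n)^i\ \in\ (f^n)^{j+1}\,\mathcal O[[X]][1/\pi]. \tag{3.1}$$

Pass to a subsequence along which $c_n\to c\neq0$. We claim that $F_c$ is integral. If not, let $j$ be minimal with $\|a_{c,j}\|>1$, and choose $e\geq1$ so that $b=\pi^ea_{c,j}$ has norm $1$. For large $n$ we have $\|a_{c_n,i}-a_{c,i}\|\le1$ for all $i\le j$. Multiplying the left side of (3.1) by $\pi^e$ then gives an integral series with reduction $-\bar b\cdot(\bar f^n)^j$. By Gauss's lemma, this integral series is divisible by $(f^n)^{j+1}$ in $\mathcal O[[X]]$. So $X^{q^n}$ divides $\bar b$ for infinitely many $n$, a contradiction.

In particular $g(Y)=F_c(0,Y)$ is integral. It satisfies $L\circ g=cL$, so $\bar g\ne0$, and composition with $g$ preserves Gauss norms. Since

$$F_c(X,Y)=F_1(g(Y),X)=\sum_j a_{1,j}(g(Y))X^j,$$

every $a_{1,j}$ is integral. Thus $F=F_1$ is a formal group over $\mathcal O$. The other assertions follow from (L1). ∎

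## 4. A formal group at the boundary

We now drop the assumption of simple roots.

### 4.1. The flow of $u$

Some iterate of $u$ has derivative $\exp(t)$ at $0$, with $0\ne t\in p^2\mathcal O$. Taking $p$-power iterates of it, choose iterates $v_n$ of $u$ with $v_n'(0)=\exp(t_n)$, such that $|t_n|/\kappa^n$ is bounded above and below by positive constants. Put $w_n=v_n-X$.

**Lemma 4.1.** *For $N$ large and all $n\ge N$, with constants independent of $n$ and $N$,*
$$|w_n|_{\rho_{n-N}}=O(\kappa^N),\qquad |w_n-t_nA|_{\rho_{n-N}}=O(\kappa^{2N}).$$

*Proof.* By (2.1) and the identity $A\circ f^j=(f^j)'A$, we have $|A|_{\rho_j}=O(\kappa^{-j})$. Let $\xi=A\,d/dX$. Then $t_n\xi$ has operator norm $O(\kappa^N)$ on the Tate algebra of radius $\rho_{n-N}$. Since $\xi(L^i)=iL^i$ for the powers $L^i$ of $L$, we have, coefficientwise,
$$v_n=L^{-1}(\exp(t_n)L)=\sum_{j\geq 0}(t_n\xi)^j(X)/j!.$$
For large $N$ this series converges in the Tate algebra and gives both estimates. ∎

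### 4.2. The boundary logarithm

Let $\mathcal O_E$ be the $\pi$-adic completion of $\breve{\mathcal O}[[X]][1/X]$. It is a complete discrete valuation ring, with fraction field $E$ and residue field $k_E=\bar k((x))$, where $x=\bar X$. Let $\tau:\mathcal O_E\to\mathcal O_E[[W]]$ be the Taylor homomorphism $b(X)\mapsto b(X+W)$. For nonzero $g$ commuting with $f$, let $g^*$ be the endomorphism $b\mapsto b\circ g$ of $\mathcal O_E$. It is defined because $\bar g\neq0$. Ring homomorphisms act on power series through their coefficients.

Put
$$\delta_N(Z)=f^N(X+Z)-f^N(X),\qquad \ell_N(Z)=\delta_N(Z)/(f^N)'(X)\in E[[Z]].$$

**Lemma 4.2.** *The $\ell_N$ converge coefficientwise to a series $\ell$, and $\ell_N',\ell'\in1+Z\mathcal O_E[[Z]]$. Moreover,*

$$(\tau\ell)(Z)=\frac{\ell(W+Z)-\ell(W)}{\ell'(W)}, \tag{4.1}$$

$$(g^*\ell)\bigl(g(X+Z)-g(X)\bigr)=g'(X)\,\ell(Z). \tag{4.2}$$

*Proof.* Since $f'\equiv0\pmod\pi$, induction gives $\delta_N\in(\pi,Z)^NZ$. In the product
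$$\ell_N'(Z)=\prod_{i<N}\frac{f'(f^i(X)+\delta_i)}{f'(f^i(X))},$$
each denominator has norm $\kappa=\|f'\|$, so the $i$-th factor lies in $1+\delta_i\mathcal O_E[[Z]]$. The product therefore converges.

Identity (4.1) holds for every $\ell_N$. For (4.2), commutation gives
$$(g^*\delta_N)\bigl(g(X+Z)-g(X)\bigr)\equiv g'(f^N(X))\,\delta_N \pmod{\delta_N^2\,\mathcal O_E[[Z]]}.$$
Divide by $(f^N)'(g(X))$, which has norm $\kappa^N$, and use the chain rule. We obtain (4.2) for $\ell_N$, up to an error in $\delta_N\ell_N\mathcal O_E[[Z]]$. This error tends to $0$ coefficientwise. ∎

Because the derivatives are integral, $\ell_N\to\ell$ and $\ell_N'\to\ell'$ uniformly on every disc $|Z|\le r<1$.

### 4.3. Evaluation at the boundary

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbf N$. The phrase "almost all $n$" refers to $\mathcal U$. For a complete valued field $C$, let $C^*$ be the ring of bounded sequences in $C$ modulo those with $\lim_{\mathcal U}|a_n|=0$. It is a complete valued field containing $C$. We write $\langle a_n\rangle$ for the class of a sequence, which need only be defined and bounded for almost all $n$. Its absolute value is $\lim_{\mathcal U}|a_n|$.

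Suppose that $C\supset\breve K$, and that $x_n\in\mathfrak m_C$ satisfy $|x_n|\to1$. The map $b\mapsto\langle b(x_n)\rangle$ on $\breve{\mathcal O}[[X]]$ sends $X$ to a unit. It thus extends to a homomorphism
$$\Theta:\mathcal O_E\longrightarrow\mathcal O_{C^*}.$$
This map is isometric, since it fixes $\pi$ and preserves units. Write $P^\Theta$ for the image of a series $P$. For $\zeta=\langle\zeta_n\rangle\in\mathfrak m_{C^*}$, truncation in $Z$ shows that

$$\ell_N^\Theta(\zeta)=\left\langle\frac{f^N(x_n+\zeta_n)-f^N(x_n)}{(f^N)'(x_n)}\right\rangle,\qquad |\langle (f^N)'(x_n)\rangle|=\kappa^N. \tag{4.3}$$

A *backward orbit* is a sequence $(x_n)_{n\ge0}$ in $\mathfrak m_C$, not identically zero, with $f(x_{n+1})=x_n$. It satisfies $|x_n|\to1$, and so eventually $|x_{n+1}|^q=|x_n|$. In particular $|x_n|\le\rho_{n+n_0}$ for some $n_0$. The estimates of Lemma 4.1 therefore hold on the disc $|X|\le|x_{n-N}|$, with constants depending on the orbit.

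**Lemma 4.3.** *Let $\Theta$ come from a backward orbit $(x_n)$. Let $\phi(Z)\in\mathcal O_{C^*}[[Z]]$ be the coefficientwise class of $v_n(x_n+Z)-x_n$, and let $z=\phi(0)=\langle w_n(x_n)\rangle$. Then $|z|<1$, and*
$$\ell^\Theta(z)=\langle t_nA(x_n)\rangle,\qquad \ell^\Theta(\phi(\zeta))=\ell^\Theta(z)+\ell^\Theta(\zeta)\quad(\zeta\in\mathfrak m_{C^*}).$$

*Proof.* By commutation,
$$f^N(x_n+w_n(x_n))-f^N(x_n)=w_n(x_{n-N}).$$
For a fixed large $N$, the right side is divisible by $\pi$. By (L2), the left side is congruent modulo $\pi$ to a unit times $w_n(x_n)^{q^N}$. Hence $|z|<1$.

The right side equals $t_nA(x_{n-N})+O(\kappa^{2N})$, and $A(x_{n-N})=(f^N)'(x_n)A(x_n)$. So (4.3) gives $\ell_N^\Theta(z)=\langle t_nA(x_n)\rangle+O(\kappa^N)$. Letting $N\to\infty$ proves the first identity.

For the second, put $y_n=f^N(x_n+\zeta_n)$. Then $|y_n|=|x_{n-N}|$ for almost all $n$, and
$$\ell_N^\Theta(\phi(\zeta))-\ell_N^\Theta(\zeta)-\ell_N^\Theta(z)=\left\langle\frac{w_n(y_n)-w_n(x_{n-N})}{(f^N)'(x_n)}\right\rangle .$$
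By Lemma 4.1, $w_n$ has Lipschitz constant $O(\kappa^N)$ on $|X|\le|x_{n-N}|$. The right side is therefore $O(\kappa^N|\ell_N^\Theta(\zeta)|)$, which tends to $0$. ∎

**Proposition 4.4.** *The series $G(W,Z)=\ell^{-1}(\ell(W)+\ell(Z))$ is a formal group of finite height over $\mathcal O_E$.*

*Proof.* Since $\ell'$ is a unit, Taylor's formula gives, as in §3, $G=\sum_jG_j(W)Z^j$ with $G_j\in\mathcal O_E[[W]][1/\pi]$. In the situation of Lemma 4.3, Taylor's formula for the local inverse of $\ell^\Theta$ at $z$ gives $\phi(Z)=\sum_jG_j^\Theta(z)Z^j$. Hence $|G_j^\Theta(z)|\le1$ for all $j$.

Every backward orbit satisfies $|A(x_n)|\ge\kappa^{-n}|A(x_0)|$. It follows that $A$ is unbounded on $D$. It also follows that $|\ell^\Theta(z)|\ge c_0|A(x_0)|$, with $c_0>0$ independent of the orbit. Varying $x_0\in D$, we see that $\ell$ is unbounded and that $|z|$ can be made arbitrarily close to $1$.

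Suppose $G_j\ne0$, and let $e$ be the first degree in which its coefficients attain the norm $\|G_j\|$. When $|z|^e>|\pi|$ we have $|G_j^\Theta(z)|=\|G_j\|\,|z|^e$. Letting $|z|\to1$ gives $\|G_j\|\le1$.

Finally, if $[p]_G$ vanished modulo $\pi$, then $\ell=p^{-1}\ell\circ[p]_G$ would be bounded. So the height is finite. ∎

## 5. The boundary group is a twist of a constant group

Let $\mathcal R$ be the ring of integers of the completed maximal unramified extension of $E$. Its residue field is $k_E^{\rm sep}$. Since $\pi$ is a uniformizer of $\mathcal R$, the field $\breve K$ is algebraically closed in $\mathcal R[1/\pi]$.

By Hensel's lemma, each $g^*$ extends to an endomorphism of $\mathcal R$. Likewise $\tau$ extends uniquely to $\tau:\mathcal R\to\mathcal R[[W]]$ with $\tau\equiv\mathrm{id}\pmod W$. The coefficient of $W$ in $\tau$ is the derivation $d/dX$.

The elements fixed by $\tau$ are exactly those of $\breve{\mathcal O}$. Indeed, suppose $\tau b=b$, and let $k_1=k_E(\bar b)$. Since $d\bar b/dx=0$, the element $\bar b$ has a $p$-th root in $k_1$, and that root is again fixed by $\tau$. So $\bar b\in\bigcap_n k_1^{p^n}=\bar k$. Now subtract a constant from $b$, divide by $\pi$, and repeat.

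We use two classical theorems.

* **(Lazard;** see [Fr68, Ch. III].**)** Over a separably closed field of characteristic $p$, formal groups of the same height are isomorphic.
* **(Lubin–Tate** [LT66, Thm. 3.1].**)** For each finite height $r$ there are a formal group $\Phi$ of height $r$ over $\mathbf F_p$ and a lift $\Gamma$ over $\mathbf Z_p[[a_1,\dots,a_{r-1}]]$ with the following property. Every lift of $\Phi$ to a complete noetherian local $\mathbf Z_p$-algebra, with any residue field of characteristic $p$, is $\star$-isomorphic to $\Gamma(\mathbf a)$ for a unique tuple $\mathbf a$ in the maximal ideal. The $\star$-isomorphism is also unique. (A $\star$-isomorphism is one that reduces to the identity.)

**Proposition 5.1.** *There are a formal group $S$ of finite height over $\breve{\mathcal O}$ and an isomorphism $\psi(T)=\omega T+\cdots$ from $S$ to $G$ over $\mathcal R$ such that*

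$$\ell\circ\psi=\omega\log_S,\qquad \tau(\omega)=\omega/\ell'(W). \tag{5.1}$$

*If $g\neq0$ commutes with $f$, and $\tilde g$ is any extension of $g^*$ to $\mathcal R$, then*

$$g'(X)\,\omega/\tilde g(\omega)\in\operatorname{End}_{\breve{\mathcal O}}(S). \tag{5.2}$$

*Proof.* The two theorems give an isomorphism $\psi:\Gamma(\mathbf a)\to G$ over $\mathcal R$. By (4.1), the series $J(Z)=G(W,Z)-W$ satisfies $(\tau\ell)\circ J=\ell/\ell'(W)$. So $J$ is an isomorphism $G\to\tau G$ over $\mathcal R[[W]]$, and it is the identity modulo $W$. Consequently
$$(\tau\psi)^{-1}\circ J\circ\psi:\ \Gamma(\mathbf a)\longrightarrow\Gamma(\tau\mathbf a)$$
is a $\star$-isomorphism. By uniqueness, $\tau\mathbf a=\mathbf a$ and this composite is the identity. Thus $S=\Gamma(\mathbf a)$ is defined over $\breve{\mathcal O}$. Comparing linear coefficients gives (5.1).

By (4.2), $J_g(Z)=g(X+Z)-g(X)$ is a homomorphism $G\to g^*G$. Hence $(\tilde g\psi)^{-1}\circ J_g\circ\psi$ is an endomorphism of $S$ over $\mathcal R$, with linear coefficient $g'\omega/\tilde g(\omega)$. Since $S$ has finite height, its endomorphism ring is finite over $\mathbf Z_p$. This coefficient is therefore algebraic over $\mathbf Q_p$, so it lies in $\breve{\mathcal O}$, and the endomorphism is defined over $\breve{\mathcal O}$. ∎

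## 6. Almost all multiplicities are equal

Let $\Sigma$ be the union of $\{0\}$ and the forward orbits of the zeros of $f'$. By Lemma 2.1 it is a finite Galois-stable subset of $\Lambda$. We have
$$m(\alpha)=m(f(\alpha))\cdot\operatorname{ord}_\alpha\bigl(f-f(\alpha)\bigr).$$
So all iterated preimages of a point $\beta\in\Lambda\setminus\Sigma$ have multiplicity $m(\beta)$.

**Theorem 6.1.** *The function $m$ takes a single value $d$ on $\Lambda\setminus\Sigma$, and $m(\alpha)$ divides $d$ for every $\alpha\in\Lambda$.*

The second assertion follows from the first, since every $\alpha\in\Lambda$ has an iterated preimage outside $\Sigma$. For the first, fix $\beta_1,\beta_2\in\Lambda\setminus\Sigma$, with multiplicities $m_1,m_2$. We will show that $m_1=m_2$. The multiplicities enter through the following lemma.

**Lemma 6.2.** *Let $\Theta$ come from a backward orbit $(\alpha_n)$ of zeros of $L$, all of multiplicity $m$. For $\zeta=\langle\zeta_n\rangle\in\mathfrak m_{C^*}$,*
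$$\langle A(\alpha_n+\zeta_n)\rangle=\frac{\ell^\Theta(\zeta)}{m\,(\ell')^\Theta(\zeta)} .$$

*Proof.* Fix $j$ with $|\alpha_j|>\max(\rho,\kappa)$. If $|y-\alpha_n|\le\kappa$, Taylor expansion gives $|f(y)-\alpha_{n-1}|\le\kappa|y-\alpha_n|$. Hence $|f^{n-j}(y)-\alpha_j|\le\kappa^{n-j+1}$ for $n\ge j$, and so $A(f^{n-j}(y))=O(\kappa^n)$. By (2.1), $A(y)=O(1)$. Cauchy's estimates now give
$$A(\alpha_n+\epsilon)=\epsilon/m+O(|\epsilon|^2)\qquad(|\epsilon|\le\kappa),$$
uniformly in $n\geq j$.

For large $N$, apply this at $\alpha_{n-N}$, with $\epsilon_n=f^N(\alpha_n+\zeta_n)-\alpha_{n-N}$. Then divide by $(f^N)'(\alpha_n+\zeta_n)$. The classes of $\epsilon_n$ and of this divisor are $\Theta((f^N)')\,\ell_N^\Theta(\zeta)$ and $\Theta((f^N)')\,(\ell_N')^\Theta(\zeta)$ respectively. We obtain
$$\langle A(\alpha_n+\zeta_n)\rangle=\frac{\ell_N^\Theta(\zeta)}{m\,(\ell_N')^\Theta(\zeta)}+O(\kappa^N).$$
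Let $N\to\infty$. ∎

### 6.1. Witt vectors

Let $\Omega$ be the completion of $k_E^{\rm alg}$. Let $\mathcal G$ be the group of continuous $\bar k$-automorphisms of $\Omega$ that preserve $k_E^{\rm alg}$. Each element of $\mathcal G$ raises absolute values to a fixed positive power. If $x'\in k_E^{\rm alg}$ and $0<|x'|<1$, then some element of $\mathcal G$ sends $x$ to $x'$, because $k_E^{\rm alg}$ is also an algebraic closure of $\bar k((x'))$. Fix $\sigma\in\mathcal G$ with $\sigma(x)=\bar f(x)$. Then $|\sigma a|=|a|^q$ for all $a\in\Omega$.

The group $\mathcal G$ acts $\breve{\mathcal O}$-linearly on
$$\mathbb A=\mathcal O\otimes_{W(k)}W(\mathcal O_\Omega)\ \subset\ \mathbb W=\mathcal O\otimes_{W(k)}W(\Omega).$$
Since $f'\equiv0\pmod\pi$, applying $f$ turns a congruence modulo $\pi^j$, for $j\ge1$, into one modulo $\pi^{j+1}$. So the elements $f^n([\sigma^{-n}x])$ converge in $\mathbb A$, where brackets denote Teichmüller lifts. We identify $X$ with their limit. It lifts $x$ and satisfies $\sigma(X)=f(X)$.

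This embeds $\breve{\mathcal O}[[X]]$ in $\mathbb A$. The embedding extends to $\mathcal R\subset\mathbb W$, lifting $k_E^{\rm sep}\subset\Omega$, and $\sigma$ restricts on $\mathcal R$ to an extension of $f^*$. The ring $\mathbb W$ is the $\pi$-adic completion of $\mathbb A[1/X]$. Successive reduction modulo $\pi$ shows that

$$\mathbb A\cap\mathcal O_E=\breve{\mathcal O}[[X]]. \tag{6.1}$$

**Lemma 6.3.** *If $b\in\mathbb W$ and $\sigma(b)=ab$ with $a\in\mathbb A$, then $b\in\mathbb A$.*

*Proof.* Suppose that $b=b_0+\pi^jb_1$, with $b_0\in\mathbb A$ and $b_1\in\mathbb W$. Then $\sigma(b_1)-ab_1\in\pi^{-j}\mathbb A\cap\mathbb W=\mathbb A$. Since $|\sigma\bar b_1|=|\bar b_1|^q$, this forces $|\bar b_1|\le1$. By induction, $b\in\mathbb A+\pi^j\mathbb W$ for every $j$, so $b\in\mathbb A$. ∎

By (5.2) there is $\nu\in\operatorname{End}(S)$ with

$$\nu\,\sigma(\omega)=f'(X)\,\omega. \tag{6.2}$$

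As $\omega$ is a unit of $\mathcal R$, we have $|\nu|=\kappa$. So $f'/\nu\in\mathbb A$, and Lemma 6.3 gives $\omega\in\mathbb A$. The field $K(\nu)$ is finite over $\mathbf Q_p$, so we may define
$$c=\lim_{\mathcal U}t_n/\nu^n\in K(\nu)^\times .$$

### 6.2. Two untilts

We use the following result of Fargues and Fontaine [FF18, §§2.2, 2.4]. Suppose that an element of $\mathbb A$ is nonzero modulo $\pi$, and that its image under the projection $\mathbb A\to\breve{\mathcal O}$ is a nonzero nonunit. Then it is a product of primitive elements of degree one. In particular it is killed by a continuous surjection $\theta:\mathbb A\to\mathcal O_C$, where $C$ is a complete algebraically closed extension of $\breve K$ with tilt $\Omega$. For $a\in\mathcal O_\Omega$ put $a^\sharp=\theta([a])$. Then $|a^\sharp|$ is a fixed positive power of $|a|$, and $\theta(b)\equiv\bar b^{\,\sharp}\pmod\pi$.

Apply this to $Q_i(X)$, where $Q_i$ is the minimal polynomial of $\beta_i$ over $K$. We get $\theta_i:\mathbb A\to\mathcal O_{C_i}$, and maps $\sharp_i$, such that $\theta_i(X)$ is a conjugate of $\beta_i$. Thus
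$$\alpha_{i,n}=\theta_i\sigma^{-n}(X)$$
is a backward orbit of zeros of $L$, all of multiplicity $m_i$.

Let $V=S(\mathfrak m_\Omega)$. It is a $\mathbf Q_p$-vector space, since $\Omega$ is perfect and $S$ has finite height. There are the standard isomorphisms
$$V\cong\varprojlim_{[p]}S(\mathfrak m_{C_i}/\pi\mathcal O_{C_i})\cong\varprojlim_{[p]}S(\mathfrak m_{C_i}),$$
which hold because $[p]$ contracts the kernels of the reduction maps. Projection to the first term is a surjection $V\to S(\mathfrak m_{C_i})$, sending $a$ to a point congruent to $a^{\sharp_i}$ modulo $\pi$. Composing with $\log_S$ gives a $\mathbf Q_p$-linear surjection
$$\eta_i:V\to C_i .$$
Its kernel is the rational Tate module of $S$, which has finite dimension.

Put $B=|\log_S|_{|\pi|}$. Points congruent modulo $\pi$ have logarithms at distance at most $B$. Hence

$$|\eta_i(a)-\log_S(a^{\sharp_i})|\le B. \tag{6.3}$$

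Give $C_1\times C_2$ the maximum norm, and let $\Pi$ be the closure of the image of $(\eta_1,\eta_2)$.

**Lemma 6.4.** *The space $\Pi\cap(0\times C_2)$ has finite dimension over $\mathbf Q_p$.*

*Proof.* Let $V_0=\{a\in V:|a^{\sharp_1}|\le|\pi|\}$. Then $\eta_1(V_0)$ contains a neighbourhood of $0$, and $\eta_2(V_0)$ is bounded by (6.3). Suppose that $(\eta_1a_j,\eta_2a_j)\to(0,y)$. We can write $a_j=a_j'+p^{e_j}a_j''$, with $a_j'\in\ker\eta_1$, $a_j''\in V_0$ and $e_j\to\infty$. Then $y=\lim\eta_2(a_j')$. So $y$ lies in $\eta_2(\ker\eta_1)$, which is finite-dimensional and hence closed. ∎

We also need to compare the two untilts at the boundary. Let $(\gamma_n)$ be a sequence in $\mathcal G$ with $|\gamma_nx|\to1$. It defines ring homomorphisms
$$\bar\Theta:\Omega\to\mathcal O_{\Omega^*},\quad a\mapsto\langle\gamma_na\rangle,\qquad\qquad \Theta_i:\mathbb A\to\mathcal O_{C_i^*},\quad b\mapsto\langle\theta_i\gamma_nb\rangle .$$
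The map $\Theta_i$ sends $X$ to a unit, so it extends to $\mathbb W$. On $\mathcal O_E$ it is the map of §4.3 attached to the points $\theta_i\gamma_n(X)$.

Applied termwise, $\sharp_i$ gives a ring homomorphism $\mathcal O_{\Omega^*}\to\mathcal O_{C_i^*}/\pi$. We have $\Theta_i(b)\equiv\bar\Theta(\bar b)^{\sharp_i}\pmod\pi$ for $b\in\mathbb A$, and hence for $b\in\mathbb W$. Therefore, for $P\in\mathbb W[[T]]$, $a\in\mathfrak m_{\Omega^*}$ and $y\in\mathfrak m_{C_i^*}$,

$$y\equiv a^{\sharp_i}\pmod\pi\quad\Longrightarrow\quad P^{\Theta_i}(y)\equiv\bigl(\bar P^{\bar\Theta}(a)\bigr)^{\sharp_i}\pmod\pi. \tag{6.4}$$

The important point is that $\bar\Theta$ does not depend on $i$.

### 6.3. Two computations of $A/\omega$

Call $\gamma\in\mathcal G$ *admissible* if $\theta_i\gamma(\omega)\neq0$ for $i=1,2$. In that case put
$$s_i(\gamma)=\frac{A(\theta_i\gamma X)}{\theta_i\gamma(\omega)}\in C_i .$$

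**Lemma 6.5.** *For every admissible $\gamma$, the point $(cs_1(\gamma),cs_2(\gamma))$ is within distance $2B$ of $\Pi$.*

*Proof.* Let $\bar\Theta,\Theta_i$ come from the sequence $(\gamma\sigma^{-n})$. The points $x_{i,n}=\theta_i\gamma\sigma^{-n}(X)$ form a backward orbit. Put $\omega_{i,n}=\theta_i\gamma\sigma^{-n}(\omega)$. By (6.2) and Lemma 2.1,
$$\nu\,\omega_{i,n}=f'(x_{i,n+1})\,\omega_{i,n+1},\qquad A(x_{i,n})=f'(x_{i,n+1})A(x_{i,n+1}).$$
So all $\omega_{i,n}$ are nonzero, and $\nu^nA(x_{i,n})/\omega_{i,n}=s_i(\gamma)$ for all $n$.

Let $z_i=\langle w_n(x_{i,n})\rangle$, which lies in $\mathfrak m_{C_i^*}$ by Lemma 4.3, and let $y_i=(\psi^{-1})^{\Theta_i}(z_i)$. By (5.1) and Lemma 4.3,
$$\log_S(y_i)=\frac{\ell^{\Theta_i}(z_i)}{\Theta_i(\omega)}=\left\langle\frac{t_nA(x_{i,n})}{\omega_{i,n}}\right\rangle=c\,s_i(\gamma).$$

For both $i$ we have $z_i\equiv z^{\sharp_i}\pmod\pi$, where $z=\langle\gamma\sigma^{-n}(\bar w_n(x))\rangle$. In particular $|z|<1$. By (6.4), there is a single element $a=\langle a_n\rangle\in\mathfrak m_{\Omega^*}$ with $y_i\equiv a^{\sharp_i}\pmod\pi$ for both $i$. By (6.3), $|cs_i(\gamma)-\eta_i(a_n)|\le2B$ for both $i$ and almost all $n$. ∎

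**Lemma 6.6.** *For every $a\in V$ there is an admissible $\gamma$ with $|m_is_i(\gamma)-\eta_i(a)|\le2B$ for $i=1,2$.*

*Proof.* Let $\bar\Theta,\Theta_i$ come from the sequence $(\sigma^{-n})$, and put $\zeta=\bar\psi^{\bar\Theta}(a)\in\mathfrak m_{\Omega^*}$. Write $\zeta=\langle\zeta_n\rangle$, with $\zeta_n\in k_E^{\rm alg}$ and $|\zeta_n|<|\sigma^{-n}x|$. Choose $\gamma_n\in\mathcal G$ with
$$\gamma_n(x)=\sigma^{-n}(x)+\zeta_n,$$
and let $\bar\Theta',\Theta_i'$ come from $(\gamma_n)$.

The maps $\bar\Theta$ and $\bar\Theta'$ induce two embeddings of $k_E^{\rm alg}$ into the residue field of $\Omega^*$. These agree on $k_E$, because $|\zeta|<1$. So they differ by an automorphism $\iota$ of $k_E^{\rm alg}/k_E$, which extends to an element of $\mathcal G$. Replacing every $\gamma_n$ by $\gamma_n\iota$, we may assume that the two embeddings are equal. Then $\Theta_i'\equiv\Theta_i$ modulo $\mathfrak m_{C_i^*}$ on $\mathcal R$, for both $i$.

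Put $z_i=\Theta_i'(X)-\Theta_i(X)$, so that $z_i\equiv\zeta^{\sharp_i}\pmod\pi$. Consider the two homomorphisms $\Theta_i'$ and $b\mapsto(\tau b)^{\Theta_i}(z_i)$ from $\mathcal R$ to $\mathcal O_{C_i^*}$. They agree on $\mathcal O_E$, and they agree modulo the maximal ideal. By uniqueness in Hensel's lemma and $\pi$-adic continuity, they are equal. So (5.1) gives
$$\Theta_i'(\omega)=\Theta_i(\omega)/(\ell')^{\Theta_i}(z_i).$$
This is a unit, so $\gamma_n$ is admissible for almost all $n$.

Apply Lemma 6.2 to the orbit $(\alpha_{i,n})$ and the point $z_i=\langle\theta_i\gamma_n(X)-\alpha_{i,n}\rangle$. We get
$$\langle m_is_i(\gamma_n)\rangle=\frac{\ell^{\Theta_i}(z_i)}{\Theta_i(\omega)}=\log_S\bigl((\psi^{-1})^{\Theta_i}(z_i)\bigr).$$
By (6.4) and the definition of $\zeta$, the argument of $\log_S$ is congruent to $a^{\sharp_i}$ modulo $\pi$. By (6.3), $\gamma=\gamma_n$ has the required property for almost all $n$. ∎

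*Proof of Theorem 6.1.* Let $\Delta$ be the operator $(y_1,y_2)\mapsto(cy_1/m_1,\,cy_2/m_2)$ on $C_1\times C_2$. By Lemmas 6.5 and 6.6, the distance from $\Delta(\eta_1a,\eta_2a)$ to $\Pi$ is bounded independently of $a\in V$. Replacing $a$ by $p^{-j}a$ and letting $j\to\infty$ shows that this distance is zero. Hence $\Delta\Pi\subset\Pi$.

Let $P$ be the minimal polynomial of $c/m_1$ over $\mathbf Q_p$. For every $a\in V$, the space $\Pi$ contains
$$P(\Delta)(\eta_1a,\eta_2a)=\bigl(0,\ P(c/m_2)\,\eta_2a\bigr).$$
The map $\eta_2$ is onto $C_2$, which has infinite dimension over $\mathbf Q_p$. So Lemma 6.4 forces $P(c/m_2)=0$. Thus $c/m_1$ and $c/m_2$ are conjugate over $\mathbf Q_p$. Taking norms gives $(m_1/m_2)^{\deg P}=1$, and therefore $m_1=m_2$. ∎

## 7. Proof of Theorem B

Let $d$ be as in Theorem 6.1, which proves assertion (3). The function $R=A^d/L$ has order $d-m(\alpha)\geq0$ at each $\alpha\in\Lambda$, and it has no other zeros or poles. It is thus holomorphic with finitely many zeros, so $R\in\mathcal O[[X]][1/\pi]$. Its order at $0$ is $d-1$. For every nonzero $g$ commuting with $f$,

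$$R\circ g=(g')^dR/g'(0). \tag{7.1}$$

**Step 1: $\omega^d=eR$ for some $e\in\breve K^\times$.**

By (6.2) and (7.1), the element $e=\omega^d/R$ satisfies $\sigma(e)=\varepsilon e$, where $\varepsilon=\lambda/\nu^d$. Comparing $\pi$-adic valuations shows that $\varepsilon\in\breve{\mathcal O}^\times$. By Lemma 6.3, $\pi^je\in\mathbb A$ for some $j$.

Let $e_0$ be the image of $\pi^je$ under the $\sigma$-invariant projection $\mathbb A\to\breve{\mathcal O}$. Then $e_0=\varepsilon e_0$. So $\pi^je-e_0$ satisfies the same equation as $e$ and projects to zero. If it were nonzero, dividing it by a power of $\pi$ and reducing would give $b\in\Omega$ with $0<|b|<1$ and $|b|^q=|b|$. This is impossible, so $e\in\breve K$.

Let $\nu_g$ be the endomorphism (5.2), for any choice of $\tilde g$. Taking $d$-th powers and using (7.1), we obtain

$$\nu_g^{\,d}=g'(0). \tag{7.2}$$

**Step 2: $[E(\omega):E]=d$, and $\mu_d\subset\operatorname{Aut}(S)$.**

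Let $d_0=[E(\omega):E]\le d$. The norm of $\omega$ is $\zeta\omega^{d_0}$ for some $d$-th root of unity $\zeta$. This root of unity lies in $\mathcal R$, hence in $\breve{\mathcal O}$. Since $\omega\in\mathbb A$, (6.1) shows that the norm lies in $\breve{\mathcal O}[[X]]$. Its $d$-th power is $(eR)^{d_0}$, which has order $(d-1)d_0$ at $0$. So $d$ divides $d_0$, and $d_0=d$.

The extension $E(\omega)/E$ is unramified. Hence, for every $\zeta\in\mu_d$, some automorphism of $\mathcal R$ over $\mathcal O_E$ sends $\omega$ to $\zeta^{-1}\omega$. Applying (5.2) with $g=X$ shows that $\zeta\in\operatorname{Aut}(S)$.

**Step 3: construction of $h$.**

Put $e_1=e/d^d$ and
$$h(T)=L^{-1}\bigl(e_1\log_S(T)^d\bigr)\in\breve K[[T]].$$
By (7.2), $g\circ h=h\circ[\nu_g]$ for every nonzero $g$ commuting with $f$. Also $h\circ[\zeta]=h$ for $\zeta\in\mu_d$. We must show that $h$ is integral.

Let $\partial=\omega\,d/dX$. By (5.1), we have $\psi=\ell^{-1}(\omega\log_S)$ and
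$$\frac{\omega}{\ell'(W)}\,\frac{d}{dW}\,\tau(b)=\tau(\partial b)\qquad(b\in\mathcal R).$$
Taylor's formula therefore gives

$$X+\psi(T)=\sum_{i\ge0}\partial^i(X)\frac{\log_S(T)^i}{i!}=:\sum_{j\ge0}h_jT^j . \tag{7.3}$$

Let $M$ be the fraction field of $\breve{\mathcal O}[[X]]$. The field $M(\omega)$ is stable under $\partial$. Each $h_j$ lies in $\mathcal R$ and is a finite $\breve K$-linear combination of the $\partial^i(X)$, so it also lies in $M(\omega)$. Let $\chi_j$ be its characteristic polynomial for $M(\omega)/M$. By Step 2 this is also its characteristic polynomial for $E(\omega)/E$. So the coefficients of $\chi_j$ lie in $M\cap\mathcal O_E$.

We claim that these coefficients have no pole at any $\alpha\in D$. Take any $M$-embedding of $M(\omega)$ in the field of Puiseux series in $X-\alpha$ over $\mathbf C_p$. In that field put $y=d\cdot A/\omega$. Then
$$L=e_1y^d,\qquad \partial y=1 .$$
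If $\alpha\notin\Lambda$, then $L-L(\alpha)$ is a local coordinate at $\alpha$, by Lemma 2.1. If $\alpha\in\Lambda$, then $y^{d/m(\alpha)}$ is a local coordinate, and the exponent is an integer by Theorem 6.1. In both cases $X$ is a power series in $y-y(\alpha)$. Since $\partial=d/dy$, so are all the $\partial^i(X)$. Thus no conjugate of $h_j$ has a pole at $\alpha$, which proves the claim.

By Weierstrass preparation, the monic polynomial $\chi_j$ therefore has coefficients in $\breve{\mathcal O}[[X]]$. Now take $\alpha=0$, where $X=L^{-1}(e_1y^d)$. The value of $h_j$ at $y=0$ is a root of $\chi_j|_{X=0}$, so it is integral. By (7.3) and Taylor's formula, this value is the coefficient of $T^j$ in $h$. Hence $h\in\breve{\mathcal O}[[T]]$.

**Step 4: $h$ is $T^d$ times a unit.**

The function $L\circ h=e_1\log_S^d$ is unbounded, so $\bar h\ne0$. Let $\partial_S=(1/\log_S')\,d/dT$. Differentiating the same identity gives $(\partial_Sh)^d=eR\circ h$. Since $eR=\omega^d$ has norm $1$, we get $\|h'\|=\|\partial_Sh\|=1$.

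Suppose that $h(\beta)=0$ with $0\neq\beta\in D$. Then $\log_S\beta=0$. The series $h(S(T,\beta))$ and $h(T)$ have no constant term and have the same composite with $L$, so they are equal. On the other hand, $z=S(T,\beta)-T$ has norm $|\beta|<1$. So
$$h(T+z)-h(T)=h'(T)z+O(z^2)$$
has norm $|\beta|\ne0$, a contradiction. The only zero of $h$ is thus $0$, of order $d$. Since $\bar h\neq 0$, it follows that $h\in T^d\breve{\mathcal O}[[T]]^\times$.

**Step 5: descent to a finite unramified extension.**

The $d$-th powers are open in $\breve K^\times$, so there is $b\in\breve K^\times$ with $e_2=e_1/b^d\in K^{\rm ur}$. Put $Y=b\log_S(T)$, so that $h=L^{-1}(e_2Y^d)$. Each derivative $(d/dY)^ih=b^{-i}\partial_S^ih$ lies both in $K(e_2)[[Y]]$ and in $\breve{\mathcal O}[[T]][1/\pi]$. Write
$$h(S(T,U))=\sum_i(\partial_S^ih)(T)\frac{\log_S(U)^i}{i!}=\sum_jH_j(T)U^j .$$
Each $H_j$ lies in $\breve{\mathcal O}[[T]]$ and is a finite $\breve K$-linear combination of the $(d/dY)^ih$. The series $\sum_jH_j'(0)U^j=(\partial_Sh)(U)$ has norm $1$, so some $H_j'(0)$ is a unit.

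In the linear combination giving this $H_j$, replace the coefficients by sufficiently close elements of $K^{\rm ur}$, and then subtract the constant term. We obtain a new coordinate $T_1\in T\,\breve{\mathcal O}[[T]]^\times$ that lies in $K'[[Y]]$, for some finite unramified extension $K'$ of $K$ containing $e_2$. The ring $\operatorname{End}(S)\subset\breve{\mathcal O}$ is finite over $\mathbf Z_p$, so we may assume that $K'$ contains it.

Now $Y\in K'[[T_1]]$. In the coordinate $T_1$, the group law $S$, its endomorphisms, and $h$ therefore all have coefficients in $K'\cap\breve{\mathcal O}=\mathcal O'$. The properties established in Steps 2–4 are unaffected by this change of coordinate. This proves assertions (1) and (2), and completes the proof of Theorem B. ∎
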